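\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{The dynamic Cauchy--Born rule for curved shock fronts in damped crystals}
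\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive multidimensional shock waves of nonlinear elastodynamics from Newton's equations for a crystal. The atoms form a stable Bravais lattice of spacing $h$ in dimension $d\ge2$. They interact through a finite-range many-body potential and are damped by dashpots of any fixed positive strength in atomic units. Consider a sufficiently weak, smooth, curved shock front of the Cauchy--Born equations that belongs to the fastest wave family, assumed simple and genuinely nonlinear. We construct initial data for the lattice such that, on the macroscopic time scale: i) the atomic positions follow the continuum deformation with error $O(h)$; ii) velocities and strains converge with the sharp rate $h$ in $L^1$; iii) the shock layer has a width of $O(1)$ atomic spacings; iv) the work of the dashpots converges to the energy lost at the shock. Earlier multidimensional justifications of the dynamic Cauchy--Born rule exclude shocks.

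No stability hypothesis is made on the shock. We prove that weak lattice shock profiles exist and are spectrally stable in rational and irrational directions alike. A uniform estimate for curved fronts then follows by using time as the variable across the layer and the lattice sites as the variables along it. The result applies to triangular and face-centered cubic Lennard-Jones crystals.
\end{abstract}

\section{Introduction}\label{sec.intro}

In 1944 von Neumann \cite{vN} proposed to compute shock waves by following a chain of point masses joined by springs. Such a chain responds to a shock with oscillations of finite amplitude, see \cite{Lax}. The remedy of von Neumann and Richtmyer \cite{vNR} was a friction acting on the scale of the spacing. In solid mechanics the same question is asked in the opposite direction: do Newton's equations for a crystal produce nonlinear elastodynamics, with the stored energy given by the Cauchy--Born rule? For continuum solutions without shocks the answer is positive. One-dimensional results are found in \cite{BLL,DST}, and multidimensional ones are due to E and Ming \cite{EM}, Ortner and Theil \cite{OT} and Braun \cite{Braun}. The failure of the undamped limit at shocks is studied in \cite{BJ}.

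Much less is known about lattices with friction. Traveling fronts in damped one-dimensional chains were constructed by Herrmann, James and Matthies \cite{HJM}. The related semi-discrete shock profiles in one dimension were analyzed in \cite{BG,BHR}. For partial differential equations, the small viscosity limit to a shock was proved in one dimension by Goodman and Xin \cite{GX}. Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} treated the curved fronts of Majda \cite{Majda} under a spectral hypothesis. Freist\"uhler and Szmolyan \cite{FS} verified that hypothesis for weak extreme shocks with Laplacian viscosity, and the inviscid stability of such shocks is due to M\'etivier \cite{Met}. These theorems do not apply to a crystal. Its layer equation contains advances and delays, its damping has no smoothing effect in space, and a curved front meets the lattice at all angles.

Our objective is to prove the dynamic Cauchy--Born rule across a curved shock. If the front reaches the site $x$ at time $T(x)$, we obtain the pointwise bound
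\[
|\dot y_h-\partial_ty|+\sum_j|D_jy_h-\partial_jy|\le C\big(h+e^{-c|t-T(x)|/h}\big)
\]
for the lattice motion $y_h$, see Theorem \ref{th.main}. The result has the following features:
\begin{enumerate}
\item it holds in every dimension $d\ge2$, for anisotropic many-body potentials;
\item the friction may be arbitrarily small in atomic units and may be frame indifferent;
\item the front need not be close to a plane, and the time interval is any compact part of its life span;
\item the stability of the shock layer is proved, and the slower sound speeds are allowed to cross.
\end{enumerate}
We know of no earlier derivation of a multidimensional elastic shock from lattice dynamics. There are two restrictions. The shock must be weak, with a threshold that depends on the friction but not on $h$. The initial data must also be prepared, as they are in \cite{GMWZ}.

Several ingredients are borrowed. The passage from a high order approximate solution to an exact one is due to Strang \cite{Strang}. The use of the front as an extra unknown, fixed by an extra condition, follows \cite{GMWZ}, and the symmetrizer method is that of Kreiss \cite{Kreiss}. The construction of profiles by a rescaled Fourier multiplier follows \cite{FP}, see also \cite{HJM}. The small amplitude spectral analysis uses the rescaling idea of \cite{FS} and an integrated energy estimate as in \cite{Goodman}.

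Section \ref{sec.model} presents the model. Section \ref{sec.analysis} contains the analysis and ends with the convergence theorem. Examples are given in Section \ref{sec.examples}, and conclusions in Section \ref{sec.concl}.

\section{A damped crystal and its Cauchy--Born equations}\label{sec.model}

Let $1/h$ be an integer and let $x$ run over the sites $h\Z^d/\Z^d$ of the torus $\T^d$. The atom $x$ has position $y(t,x)\in\R^d$, where $y-F_0x$ is periodic for a fixed matrix $F_0$. For $\rho\in\Z^d$ put
\[
S_\rho y(x)=y(x+h\rho),\qquad D_\rho=(S_\rho-1)/h,\qquad D_\rho^*=D_{-\rho}.
\]
We write $S_j,D_j$ when $\rho$ is the $j$-th unit vector $\mathbf e_j$. Let $\cR\subset\Z^d$ be a finite set containing these vectors, and let $Dy=(D_\rho y)_{\rho\in\cR}$. Newton's equations are
\begin{equation}\label{eq.newton}
\ddot y+\sum_{\rho\in\cR}D_\rho^*\Big(V_\rho(Dy)+h\,\kappa_\rho(Dy)D_\rho\dot y\Big)=0 .
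\end{equation}
Here $V$ is a smooth site potential with partial derivatives $V_\rho,V_{\rho\varsigma},\dots$, and the $\kappa_\rho$ are smooth real symmetric matrices. In atomic units the parameter $h$ disappears from \eqref{eq.newton}. Only arguments near $F_0\cR=(F_0\rho)_\rho$ will occur, so we may take $V$ and $\kappa_\rho$ to be defined everywhere. The Cauchy--Born equations are
\begin{equation}\label{eq.cb}
\partial_t^2y=\operatorname{div}W'(\nabla y),\qquad W(F)=V(F\cR).
\end{equation}

Let $\Delta_\rho(\theta)=e^{i\theta\cdot\rho}-1$ and $\Delta=(\Delta_{\mathbf e_j})_j$. With coefficients evaluated at $F\cR$, define
\begin{gather*}
H_F(\theta)=\sum\Delta_\rho(-\theta)V_{\rho\varsigma}\Delta_\varsigma(\theta),\qquad
K_F(\theta)=\sum\Delta_\rho(-\theta)\kappa_\rho\Delta_\rho(\theta),\\
P_F(\omega,\theta)=\omega^2+\omega K_F(\theta)+H_F(\theta).
\end{gather*}
The quadratic part $Q_F(\theta)$ of $H_F$ is the acoustic tensor. Its largest eigenvalue is $\lambda_F(\theta)$, with unit eigenvector $r$. We assume:
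\begin{enumerate}
\item[(H1)] $H_{F_0}(\theta)\ge c|\Delta(\theta)|^2$ and $K_{F_0}(\theta)\ge c|\Delta(\theta)|^2$ for real $\theta$, with $c>0$.
\item[(H2)] There is a quadratic form $W_0$, vanishing on rank-one matrices, with $(W+W_0)''(F_0)>0$.
\item[(H3)] $\cD$ is a compact set of unit vectors $n$ for which $\lambda_{F_0}(n)$ is simple and $W'''(F_0)[r\otimes n]^3\ne0$.
\end{enumerate}
Condition (H1) says that all phonons are stable and damped, and (H3) is genuine nonlinearity. Condition (H2) holds whenever $W''(F_0)[GF_0]^2\ge c|G+G^T|^2$, as it does in a stable stress-free crystal: take $W_0(GF_0)$ to be a small positive multiple of $(\operatorname{tr}G)^2-\operatorname{tr}G^2$. All three conditions persist near $F_0$. Taking the real part of $\bar\omega(P_Fa,a)$ for $\omega\neq0$, we see that
\begin{equation}\label{eq.damped}
P_F(\omega,\theta)\text{ is invertible if }\re\omega\ge0,\ \theta\in\R^d/2\pi\Z^d,\ (\omega,\theta)\ne0 .
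\end{equation}

\begin{definition}\label{def.front}
A \emph{shock front of size $\delta_0$} on an open time interval $\cI$ is a continuous weak solution $y$ of \eqref{eq.cb}, with $y-F_0x$ periodic and $|\nabla y-F_0|\le\delta_0$, for which there is $T\in C^\infty(\T^d)$ with the following properties. With $s=t-T(x)$, the solution coincides on $\pm s\ge0$ with smooth functions $y^\pm$. On the front $s=0$, the vector $k=\nabla T$ is nonzero, $k/|k|\in\cD$, and $F^\pm=\nabla y^\pm$ satisfy Lax's inequalities
\[
\lambda_{F^-}(k)<1<\lambda_{F^+}(k).
\]
\end{definition}

Thus the sign $-$ refers to the material ahead of the shock. Jumps are written $[u]=u^+-u^-$.

We shall also use a first order form of \eqref{eq.newton}, for $u=(v,F)$ with $v=\dot y$ and columns $F_j=D_jy$. Write each $D_\rho y$ as a signed sum $e_\rho(F)$ of translates of the $F_j$ along a lattice path, and consider
\begin{subequations}\label{eq.first}
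\begin{align}
\dot v&=-\sum_\rho D_\rho^*\big(V_\rho(e(F))+h\kappa_\rho(e(F))D_\rho v\big)+\sum_jD_j\,\partial_{F_j}W_0(F),\\
\dot F_j&=D_jv-h\sum_iD_i^*c_{ij},\qquad c_{ij}=D_iF_j-D_jF_i .
\end{align}
\end{subequations}
The last term of each equation vanishes on discrete gradients. Hence every solution of \eqref{eq.newton} solves \eqref{eq.first}. (The exact preservation of curl constraints by fields that remain discrete gradients is used for Lagrangian finite volume schemes in \cite{BDLM}.) The two added terms make the continuum energy convex and damp the curl, which obeys
\begin{equation}\label{eq.curl}
\dot c_{ij}=-h\sum_lD_l^*D_lc_{ij}.
\end{equation}

System \eqref{eq.first} has the conservation form $\dot u=\sum_jD_j^*\hat f_j(u)$, where $\hat f_j$ is a smooth function, independent of $h$, of finitely many translates of $u$. On constant states $\hat f_j$ equals
\[
f_j(u)=-\big(\partial_{F_j}(W+W_0),\,v\otimes\mathbf e_j\big).
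\]
The matrices $A(\theta)=\sum\theta_jf_j'(u)$ are symmetric for the inner product defined by $E=\operatorname{diag}(I,(W+W_0)'')$. Their nonzero eigenvalues are the square roots, with both signs, of the eigenvalues of $Q_F(\theta)$.

\section{Convergence analysis}\label{sec.analysis}

We write $\re M$ for the Hermitian part of a matrix or operator. We fix a smooth function $\chi_+$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and put $\chi_-=1-\chi_+$.

Two standard tools are used, see \cite{BS}. The first is the smooth solvability of linear symmetric hyperbolic systems with data on a spacelike Cauchy surface. The second is the pseudodifferential calculus with a parameter $\gamma\ge1$. For matrix symbols that are smooth and homogeneous in $(\gamma,\xi)$ and have bounded $x$-derivatives, products and adjoints are given by the symbols up to operators of one order less. A symbol of order $m$ with nonnegative Hermitian part defines an operator whose Hermitian part is at least $-C|(\gamma,D)|^{m-1}$ (the sharp G{\aa}rding inequality).

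\subsection{Planar shock profiles}

In this subsection and the next, $h=1$. The linearization of \eqref{eq.first} at a constant state near $F_0$ acts on the mode $e^{i\theta\cdot x}$ as $\dot u=-C(\theta)u$, where
\[
C(\theta)=iA(\theta)+B(\theta)+O(|\theta|^3),\qquad B(\theta)=\sum B_{jl}\theta_j\theta_l .
\]

\begin{lemma}\label{lem.diss}
For real $\theta\notin2\pi\Z^d$ the eigenvalues of $C(\theta)$ have positive real part. For real $\theta\ne0$, every eigenvector $a$ of $A(\theta)$ satisfies $\re(EB(\theta)a,a)>0$.
\end{lemma}

\begin{proof}
The space of gradients $(v,\phi\otimes\Delta(\theta))$ is invariant. On it the eigenvalues of $-C$ are the roots of $\det P_F(\cdot,\theta)$, and on the quotient $C=|\Delta|^2$ by \eqref{eq.curl}. The first claim follows from \eqref{eq.damped}.

The range of $A(\theta)$ consists of the vectors $(v,\phi\otimes\theta)$. If $A(\theta)a=0$, expanding \eqref{eq.curl} at the frequency $t\theta$, $t\to0$, shows that $B(\theta)a-|\theta|^2a$ lies in this range. The range is $E$-orthogonal to $a$, which proves the claim in this case.

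If $A(\theta)a=\sigma a$ with $\sigma\ne0$, then $a=(v,\phi\otimes\theta)$ with $v\ne0$. Put $a_t=(v,\phi\otimes\Delta(t\theta)/(it))$, and give such vectors the squared norm $|v|^2+t^{-2}(H_F(t\theta)\phi,\phi)$. The associated inner product tends to that of $E$, and
\[
\re\langle(C(t\theta)-it\sigma)a_t,a_t\rangle=(K_F(t\theta)v,v)\ge ct^2|\theta|^2|v|^2 .
\]
Finally, $t^{-2}(C(t\theta)-it\sigma)a_t$ tends to $B(\theta)a$ plus an element of the range of $A(\theta)-\sigma$, which is $E$-orthogonal to $a$.
\end{proof}

Let $(F,k)=(F^-,k)$ be as in Definition \ref{def.front}. Then $|k|\simeq1$, and we set
\[
\delta=1-\lambda_F(k)\in(0,C\delta_0],\qquad g=-\tfrac12W'''(F)[r\otimes k]^3,\qquad b=\sum(k\cdot\rho)^2\,r\cdot\kappa_\rho(F\cR)r .
\]
We choose the sign of $r$ so that $g>0$. Both $g$ and $b$ are bounded away from zero. With $a=[v]$, the jump conditions are $[F]=-a\otimes k$ and $a+[W'(F)]k=0$. Eliminating the components of $a$ orthogonal to $r$ leaves $\delta(r\cdot a)=g(r\cdot a)^2+O(|r\cdot a|^3)$. So there is exactly one small nonzero solution, and
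\begin{equation}\label{eq.hug}
a=\frac\delta g\,r+O(\delta^2),\qquad\lambda_{F^+}(k)=1+\delta+O(\delta^2).
\end{equation}

We look for solutions $y=Fx+v^-t+\int_{-\infty}^zU$ of \eqref{eq.newton}, with $z=t-k\cdot x$. Put $M_\rho U(z)=\int_0^{k\cdot\rho}U(z-\tau)\,d\tau$. Then $D_\rho=-\partial_zM_\rho$ on functions of $z$, and one integration gives
\[
\cF(U):=U+\sum_\rho M_\rho^*\Big(V_\rho(F\cR-MU)-V_\rho(F\cR)-\kappa_\rho(F\cR-MU)M_\rho U'\Big)=0 .
\]
Let $Z=\delta z$, and fix $\alpha_0>0$ with $\alpha_0b\le1/2$ for all $(F,k)$ in question. Let $X_\alpha$ be the space of functions $c\chi_+(Z)+\phi(Z)$ with $c\in\R^d$ and $\cosh(\alpha Z)\phi\in H^2(dZ)$.

\begin{lemma}\label{lem.profile}
For small $\delta_0$ the equation $\cF(U)=0$ has a solution with $U(+\infty)=a$ and
\[
U/\delta=U_0(Z)\,r+O(\delta)\quad\text{in }X_{\alpha_0},\qquad U_0(Z)=\frac1{g(1+e^{-Z/b})}.
\]
For $0\le\alpha\le\alpha_0$ the operator $\cF'(U)$ maps $X_\alpha$ onto itself, with kernel spanned by $U'$. The profile is smooth in $(z,F,k)$ and reaches its limits exponentially, with all derivatives. If $G\in X_\alpha$ has these two properties, so does the solution of $\cF'(U)\phi=G$, $r\cdot\phi(0)=0$.
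\end{lemma}

\begin{proof}
The linear part of $\cF$ at $0$ is $m(\partial_z)$, where $m(\nu)=\nu^{-2}P_F(\nu,i\nu k)$. By \eqref{eq.damped}, $m$ is invertible for imaginary $\nu\ne0$, and it tends to $I$ at infinity in vertical strips. We have $m(0)=I-Q_F(k)$. Since $r\cdot H_F(\theta)r$ is even, $r\cdot m(\nu)r=\delta-b\nu+O(\nu^2)$. The Schur complement formula therefore gives
\[
m(\nu)^{-1}=\frac{r\otimes r}{\delta-b\nu}+O(1),\qquad|\re\nu|\le\alpha_0\delta .
\]
A bounded holomorphic multiplier in this strip acts on $X_\alpha$, with norm controlled by its supremum.

Write $U=\delta\tilde U$ and $\cF(U)=m(\partial_z)U-\delta^2J(\tilde U)$. The map $J$ is bounded in $C^2$ on bounded subsets of $X_{\alpha_0}$, because $M_\rho\partial_z=-D_\rho$ is bounded. If one $Z$-derivative is given up, $J$ differs by $O(\delta)$ in $C^1$ from $J_0(\tilde U)=-\frac12W'''(F)[\tilde U\otimes k]^2k$. The operator $(1-b\partial_Z)^{-1}$ regains that derivative. So the equation reads
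\[
\tilde U=r\,(1-b\partial_Z)^{-1}\,r\cdot J_0(\tilde U)+O(\delta),
\]
with an error that is small in $C^1$. The limit equation $U_0-bU_0'=gU_0^2$ has the stated solution. Its linearization $1-2gU_0-b\partial_Z$ is onto, with kernel $U_0'$, for all weights $0\le\alpha<1/b$. Adding the condition $r\cdot\tilde U(0)=U_0(0)$ makes the linearized problem invertible. The contraction principle and a Neumann series now give $U$ and the claim on $\cF'(U)$. The limit $U(+\infty)$ is a small nonzero solution of the jump conditions, so it equals $a$.

The $z$-derivative of $\cF(U)=0$ expresses $U'$ through translates and averages of $U$. This gives weighted bounds for all $z$-derivatives, and the linear equation is treated in the same way. Parameters enter through smooth coefficients and translations, so each parameter derivative costs at most one $z$-derivative. Difference quotients and the invertibility just proved then give all parameter derivatives, by induction.
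\end{proof}

The corresponding solution of \eqref{eq.first} is denoted by $\Phi(z)$. It joins $u^-$ to $u^+$, and $\Phi'(0)\ne0$.

\subsection{Stability of planar shocks}

Let $\zeta=(\gamma,\xi)$ with $\gamma\ge0$. On perturbations $e^{\gamma t+i\xi\cdot x}w(z)$, the linearization of \eqref{eq.first} at $\Phi$ is
\begin{equation}\label{eq.L}
\cL(\zeta)=\gamma+\partial_z+\sum_{j,\rho}(1-S_j^{-1})C_{j\rho}(z)S_\rho,\qquad S_\rho w=e^{i\xi\cdot\rho}w(z-k\cdot\rho),
\end{equation}
where the $C_{j\rho}$ are the partial derivatives of $\hat f_j$ along $\Phi$. With derivatives of $\lambda=\lambda_{F^-}$ taken at $k$, put
\[
\ell=\frac{2\gamma+i\nabla\lambda\cdot\xi}{\delta^2},\qquad\mu=\frac{\nabla^2\lambda[\xi,\xi]}{2\delta^3},\qquad\eps=|\ell|+\sqrt\mu,\qquad\hat\ell=\frac\ell\eps,\qquad\hat\mu=\frac\mu{\eps^2}.
\]
The function $\lambda$ is a maximum of uniformly positive quadratic forms, so it is uniformly convex. Hence $\mu\simeq\delta^{-3}|\xi|^2$ and $|\zeta|\lesssim\delta^{3/2}\eps$.

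If $\delta$, $\nu$ and $\zeta/\nu$ are small, then $P_{F^\pm}(\gamma+\nu,\xi+i\nu k)$ has $d-1$ eigenvalues of size $|\nu|^2$ and one simple eigenvalue
\[
\pi^\pm=(\gamma+\nu)^2-\nu^2\lambda_{F^\pm}(k-i\xi/\nu)-b\nu^3+o(|\nu|^3).
\]
Taylor's formula and \eqref{eq.hug} give two expansions as $\delta\to0$, locally uniformly in $N\ne0$:
\begin{align}
\delta^{-3}\pi^-&=N^2-bN^3+\ell N+\mu+o(1+\mu)&&\text{if }\nu=\delta N,\ \gamma=O(\delta^2),\ \xi=o(\delta),\label{eq.E1}\\
\delta^{-3}\eps^{-2}\pi^+&=-N^2+\hat\ell N+\hat\mu+o(1)&&\text{if }\nu=\delta\eps N,\ \eps\to0.\label{eq.E2}
\end{align}
If $P_{F^+}$ is replaced by its homogeneous part $\omega^2+Q_{F^+}$, then \eqref{eq.E2} holds without any restriction on $\eps$.

\begin{theorem}\label{th.spec}
For small $\delta_0$, the operator $\cL(\zeta)$ is injective on $H^1(\R)$ for every nonzero $\zeta\in[0,\infty)\times[-\pi,\pi]^d$.
\end{theorem}

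\begin{proof}
Suppose that there are counterexamples with $\delta_0\to0$. We pass to subsequences freely. By \eqref{eq.curl} and the Fourier transform, an element of the kernel has zero curl. It therefore equals $(\omega\phi,(D_j\phi)_j)$, where $\omega=\gamma+\partial_z$ and $0\ne\phi\in H^2$. With $e=D\phi$,
\begin{equation}\label{eq.phi}
\omega^2\phi+\sum D_\rho^*\big(\hat V_{\rho\varsigma}e_\varsigma+\kappa_\rho\,\omega e_\rho\big)=0 .
\end{equation}
Here $V_{\rho\varsigma}$ and $\kappa_\rho$ are evaluated on the profile, and $\hat V_{\rho\varsigma}$ includes the derivative of the friction coefficient. Both $\hat V_{\rho\varsigma}-V_{\rho\varsigma}$ and $\partial_zV_{\rho\varsigma}$ are $O(\delta^2e^{-\alpha_0|Z|})$.

\emph{Step 1: compactness.} Normalize $\int e^{-\alpha_0|Z|}|e|^2dZ=1$. By (H1) and perturbation, the forms defined by $V_{\rho\varsigma}$ and $\kappa_\rho$ are coercive on discrete gradients. Test \eqref{eq.phi} first with $\omega\phi$ and then with $D_j^*D_j\phi$. Since $\|\omega e\|^2=\gamma^2\|e\|^2+\|e'\|^2$, we obtain in $L^2(dz)$
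\[
\gamma\|e\|^2+\|\omega e\|^2+\|D_je\|^2\lesssim\delta^2\int e^{-\alpha_0|Z|}|e|^2dz=\delta .
\]
Moreover $\|e\|^2\ge1/\delta$ and $|e^{i\xi_j}-1|\,\|e\|\lesssim\|D_je\|+\|e'\|$. Hence $\gamma=O(\delta^2)$ and $\xi=O(\delta)$. In $L^2(dZ)$, the derivative $\partial_Ze$ is bounded and $\omega e\to0$. So $|e|\lesssim\langle Z\rangle^{1/2}$, and $e$ converges locally uniformly to some $e_\infty\ne0$.

\emph{Step 2: the symbol ahead of the shock.} Write $\nu=\nu_1+i\sigma$, $\omega=\gamma+\nu$, $\theta=\xi+i\nu k$ and $\theta_1=\re\theta$. We claim that for a small fixed $\alpha\in(0,\alpha_0)$ the matrix $P=P_{F^-}(\omega,\theta)$ is invertible for $0\le\nu_1\le\alpha\delta$, and that
\begin{equation}\label{eq.mult}
(1+|\omega|)\,|\Delta(\theta)|^2\,|P^{-1}|\lesssim1/\delta\qquad\text{for }\nu_1=\alpha\delta .
\end{equation}
For $\sigma$ bounded away from zero, $|P^{-1}|\lesssim\sigma^{-2}$ by \eqref{eq.damped}. For small $\sigma$, if $|\omega|/|\theta|$ is large or small, then $|P^{-1}|\lesssim(|\omega|+|\theta|)^{-2}$.

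In the remaining case $|\omega|\simeq|\theta|$, take a unit vector $a$ and consider the real positive form $\mathsf q(\theta)=(Q_{F^-}(\theta)a,a)$. Since $\mathsf q(k)\le1-\delta$, the Cauchy--Schwarz inequality gives
\begin{align*}
\re\bar\omega\big(\omega^2+\mathsf q(\theta)\big)&=(\gamma+\nu_1)\big(|\omega|^2+\mathsf q(\theta_1)-\nu_1^2\mathsf q(k)\big)+2\sigma\nu_1\mathsf q(\theta_1,k)\\
&\ge\gamma\,\mathsf q(\theta_1)+\nu_1\delta|\omega|^2 .
\end{align*}
The remainder $H-Q$ is cubic and is Hermitian for real arguments. It contributes $O(\gamma|\theta_1|^3+\nu_1|\theta|^3)$ to $\re\bar\omega(Pa,a)$. The friction contributes at least $|\omega|^2(c|\theta_1|^2-C\nu_1|\theta|)$. For small $\alpha$, therefore,
\[
\re\bar\omega(Pa,a)\gtrsim|\omega|^2(\nu_1\delta+|\theta_1|^2)\gtrsim|\omega|^2|\theta|^2 .
\]
This proves the claim, since $|\omega|\ge\nu_1$.

\emph{Step 3: the limit equation.} Equation \eqref{eq.phi} can be written as
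\begin{equation}\label{eq.G}
P_{F^\pm}\phi=-\sum D_\rho^*G_\rho^\pm,\qquad G_\rho^\pm=\sum_\varsigma(\hat V_{\rho\varsigma}-V_{\rho\varsigma}^\pm)e_\varsigma+(\kappa_\rho-\kappa_\rho^\pm)\omega e_\rho .
\end{equation}
By Step 1 and Lemma \ref{lem.profile}, $G_\rho^-/\delta$ converges in $e^{\alpha Z}L^2(dZ)$ to $-U_0\sum V_{\rho\varsigma\tau}[e_{\infty,\varsigma},(k\cdot\tau)r]$. By Step 2 and the Paley--Wiener theorem, $\phi\in e^{\alpha Z}L^2$. On the line $\re\nu=\alpha\delta$ the Laplace transforms satisfy
\[
\hat e_\rho=-\sum_\varsigma\big(\delta\,\Delta_\rho(\theta)P^{-1}\Delta_\varsigma(-\theta)\big)\,\hat G^-_\varsigma/\delta .
\]
These multipliers are uniformly bounded by \eqref{eq.mult}. Put $\nu=\delta N$.

If $\xi/\delta\to\xi_0\ne0$, then $\delta^{-2}P\to N^2+Q_{F_0}(\xi_0+iNk)$. The determinant of this matrix is not identically zero, since otherwise $\lambda$ would be constant on a segment through $k$. So the multipliers tend to zero almost everywhere, and $e_\infty=0$. By \eqref{eq.E1} the same happens if $\xi/\delta\to0$ and $|\ell|+\mu\to\infty$. Both cases contradict Step 1.

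Hence $\ell$ and $\mu$ converge, and we use the same letters for their limits. By \eqref{eq.mult} and \eqref{eq.E1}, $e\to e_\infty$ and $\omega e\to0$ in $e^{\alpha Z}L^2$. Moreover $e_{\infty,\rho}=-(k\cdot\rho)\,r\,\varphi'$, where $\varphi\in e^{\alpha Z}H^3$ is scalar and
\begin{equation}\label{eq.KP}
b\varphi'''+(c_0\varphi')'=\ell\varphi'+\mu\varphi,\qquad c_0=2gU_0-1=\tanh\frac Z{2b}.
\end{equation}

\emph{Step 4: the case $(\ell,\mu)\ne0$.} Integration from $-\infty$ gives
\begin{equation}\label{eq.KPint}
b\varphi''+c_0\varphi'=\ell\varphi+\mu\int_{-\infty}^Z\varphi .
\end{equation}
Recall that $\re\ell\ge0$. If $\mu>0$, the polynomial $bN^3+N^2-\ell N-\mu$ has no imaginary root. If $\mu=0$, the polynomial $bN^2+N-\ell$ has none. Since $\varphi$ grows at most polynomially at $+\infty$, it decays there exponentially, as does every term of \eqref{eq.KPint}. Multiplying by $\bar\varphi$ and taking real parts, we find
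\[
-b\|\varphi'\|^2-\tfrac12\int c_0'|\varphi|^2=\re\ell\,\|\varphi\|^2 .
\]
So $\varphi=0$, a contradiction.

\emph{Step 5: the case $\ell=\mu=0$.} Now $\eps\to0$, and \eqref{eq.KPint} shows that $\varphi'$ is a nonzero multiple of $U_0'$. We may assume that $\hat\ell$ and $\hat\mu$ converge.

We first show that $\pi^+$ has a zero $\nu_*=\delta\eps N_*$ with $\re N_*>0$ and $|N_*|\simeq1$. Increase $\gamma$ by $t\delta^2\eps/2$, $0\le t\le1$. The limit in \eqref{eq.E2} becomes $-N^2+(\hat\ell+t)N+\hat\mu$. Its nonzero roots stay inside a fixed annulus around $0$, and for $t=1$ one of them has positive real part. By \eqref{eq.damped}, $\pi^+$ has no imaginary zero for any $t$. So the number of its zeros in the right half of the annulus is independent of $t$, and it is positive.

The Laplace transform of \eqref{eq.G} with the sign $+$ converges at $\nu_*$, because $0<\re\nu_*<\alpha\delta$. Multiply it by a unit left null vector of $P_{F^+}$, which may be chosen to tend to $r$, and divide by $\nu_*$. We have $\Delta_\rho(-\theta)/\nu_*\to k\cdot\rho$. By Step 3, $G^+/\delta$ converges in $L^1(e^{\alpha'|Z|}dZ)$ for some $\alpha'>0$. In the limit,
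\[
\int(U_0-1/g)\,U_0'\,dZ=0 .
\]
But this integral equals $-1/(2g^2)$.
\end{proof}

At $\zeta=0$ we have $\cL(0)=\partial_z\cM$, where $\cM=I-\sum M_{\mathbf e_j}^*C_{j\rho}S_\rho$. Its limits $\cM^\pm$ at $\pm\infty$ are convolutions with compactly supported measures of mass
\[
\cA^\pm=I-A^\pm(k).
\]
The eigenvalues of $\cA^-$ are positive. The matrix $\cA^+$ is invertible and has exactly one negative eigenvalue.

\begin{corollary}\label{cor.coercive}
Fix a profile. For $\zeta$ in a compact subset of $([0,\infty)\times[-\pi,\pi]^d)\setminus\{0\}$ we have $\|w\|_{H^1}\lesssim\|\cL(\zeta)w\|$. Moreover, if $w'\in L^2$, then
\begin{equation}\label{eq.M}
|w(0)|+\|w'\|\lesssim|\cM w(0)|+\|(\cM w)'\|+|\Phi'(0)\cdot w(0)| .
\end{equation}
\end{corollary}

\begin{proof}
By Lemma \ref{lem.diss} the limits of $\cL(\zeta)$ at $\pm\infty$ are invertible. So are $\cM^\pm$, whose symbols are $I+C^\pm(-\sigma k)/(i\sigma)$. Patching the inverses with $\chi_\pm$ shows that $\cL(\zeta):H^1\to L^2$ and $\cM:L^2\to L^2$ are Fredholm. The first claim now follows from Theorem \ref{th.spec}.

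Give $w$ the norm $|w(0)|+\|w'\|$. The map $w\mapsto(\cM w)'-\cM w'$ is compact into $L^2$, so it suffices to identify the kernel of $\cM$. If $\cM w=0$, then $\cM^\pm(\chi_\pm w)$ decay exponentially, and hence $w\in L^2$. By \eqref{eq.curl} its curl vanishes, so $w=(v,(-M_{\mathbf e_j}v)_j)$ with $\cF'(U)v=0$. By Lemma \ref{lem.profile}, $w$ is a multiple of $\Phi'$.
\end{proof}

Long waves require a symmetrizer. For $\xi\in\R^d$ and on each side of the shock, define
\[
\cG=-\cA^{-1}(\gamma+iA(\xi)),\qquad\cV=\cA^{-1}\sum B_{jl}(i\xi_j-k_j\cG)(i\xi_l-k_l\cG).
\]
Let also $\beta(\zeta)=\gamma[u]+i\sum\xi_j[f_j]$.

\begin{lemma}\label{lem.sym}
For small $\delta_0$ there are Hermitian matrices $\Sigma^\pm$ and $\Pi^\pm$, homogeneous of degrees $0$ and $1$ in $\zeta\ne0$, and smooth in $\zeta$ and in the parameters near $(F^\pm,k)$, such that
\begin{equation}\label{eq.sym}
\re(\Sigma\cG)\ge c\gamma,\qquad\re(\Sigma\cV+\Pi\cG)\ge c|\zeta|^2
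\end{equation}
on each side. Moreover $\Sigma^-<0$, and $(\Sigma^+a,a)>0$ for $a=(\cA^+)^{-1}\beta(\zeta)$.
\end{lemma}

\begin{proof}
We first work behind the shock. We claim that each $\zeta\ne0$ satisfies one of two conditions:
\begin{enumerate}
\item[(a)] $(E\cA^{-1}\beta,\beta)<0$;
\item[(b)] $\cG$ has an eigenvalue with positive real part whose left eigenvector $l$ satisfies $l\cA^{-1}\beta\ne0$.
\end{enumerate}
Take counterexamples with $\delta_0\to0$ and with $\hat\ell,\hat\mu$ convergent.

Suppose first that $|\hat\ell|^2>\hat\mu$ in the limit. The top eigenvalue of $A(k)$ is $\lambda_{F^+}(k)^{1/2}=1+\delta/2+O(\delta^2)$. Let $\mathbf r$ be its $E$-unit eigenvector. By \eqref{eq.hug}, $\beta=\tau(\gamma\mathbf r+iA(\xi)\mathbf r+O(\delta|\zeta|))$ with $|\tau|\simeq\delta$. The component of $\beta/\tau$ along $\mathbf r$ is $\frac12\delta^2(\ell+o(\eps))$. By the second order perturbation formula, the orthogonal component contributes half the Hessian of $\lambda_{F^+}^{1/2}$ in the direction $\xi$, up to $o(\delta^3\eps^2)$. This is $\frac12\delta^3(\mu+o(\eps^2))$. Thus
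\[
(E\cA^{-1}\beta,\beta)=\tfrac12\tau^2\delta^3\eps^2\big(\hat\mu-|\hat\ell|^2+o(1)\big),
\]
and (a) holds.

Suppose next that $|\hat\ell|^2\le\hat\mu$. Then $N^2-\hat\ell N-\hat\mu$ has no imaginary root, so it has a root with positive real part. By \eqref{eq.E2} and Hurwitz's theorem there are $\nu$ with $\re\nu>0$, $|\nu|\simeq\delta\eps$, and a unit row vector $l_0$ with $l_0(\gamma+\nu+iA(\theta))=0$, where $\theta=\xi+i\nu k$. Then $l=l_0\cA$ is a left eigenvector of $\cG$ for the eigenvalue $\nu$. Since $\zeta/\nu\to0$, the vector $l_0$ tends to a multiple of $\mathbf r^TE$. The jump condition $[u]=\sum k_j[f_j]$ gives
\[
l_0\beta=l_0\sum i\theta_j\big([f_j]-f_j'(u^+)[u]\big)=\tfrac12\nu\Big(l_0\sum k_jf_j''([u],[u])+o(\delta^2)\Big).
\]
This is nonzero because $g\ne0$. So (b) holds, and the claim is proved.

For $\gamma>0$ the matrix $\cG$ has no imaginary eigenvalue. The number of its eigenvalues with positive real part is therefore the same as at $\xi=0$, namely one. By continuity it is at most one at $\gamma=0$. So the eigenvalue in (b) is simple, and $l$ is smooth nearby. Cover the part of the unit half-sphere where (a) fails by finitely many such neighborhoods, with cutoffs $\chi_i\ge0$, and put
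\[
\Sigma^-=-E^-\cA^-,\qquad\Sigma^+=-E^+\cA^++C_1\sum\chi_i\,l_i^*l_i .
\]
Then $\re(\Sigma\cG)\ge\gamma E$, and the two sign conditions hold for large $C_1$.

Now let $\cG a=i\sigma a$ with $\sigma$ real and $a\ne0$. Then $\gamma=0$, the vector $\theta=\xi-\sigma k$ is nonzero, and $a$ is an eigenvector of $A(\theta)$. Also $l_ia=0$. Lemma \ref{lem.diss} gives
\begin{equation}\label{eq.kyp}
\re(\Sigma\cV a,a)=\re(EB(\theta)a,a)>0 .
\end{equation}
The existence of $\Pi$ follows by the duality argument of the Kalman--Yakubovich--Popov lemma, cf.\ \cite{Rantzer}. If no $\Pi$ existed at some $\zeta$, separation would give a nonzero matrix $X\ge0$ with $\cG X+X\cG^*=0$ and $\operatorname{tr}(X\re(\Sigma\cV))\le0$. The range of $X$ is invariant under $\cG$, and $X^{-1/2}\cG X^{1/2}$ is skew-Hermitian on it. So $X=\sum a_ia_i^*$, where the $a_i$ are eigenvectors of $\cG$ with imaginary eigenvalues. This contradicts \eqref{eq.kyp}. The condition on $\Pi$ is open and convex, so a partition of unity gives a smooth choice.
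\end{proof}

\subsection{Approximate solutions}

From now on $\delta_0$ is small, a shock front of size $\delta_0$ is fixed, and $z=(t-T(x))/h$. Constants may depend on the front. Let $\Phi(x,z)$ be the profile belonging to the point of the front above $x$. We fix $[0,t_*]\subset\cI$. We shrink $\cI$ slightly when needed, and cut off functions of $x$ that are defined only where $T(x)\in\cI$.

\begin{lemma}\label{lem.approx}
For every $n$ there is a smooth $y^a=y+O(h)$ that solves \eqref{eq.newton} with a uniform error $O(h^n)$. The state $u^a=(\dot y^a,(D_jy^a)_j)$ equals $u^0(t,x,z)+O(h)$. Here $u^0$ is smooth, converges exponentially to $u^\pm(t,x)$ with all derivatives, and satisfies $u^0(T(x),x,z)=\Phi(x,z)$.
\end{lemma}

\begin{proof}
Let $\cC$ be the class of functions of $(h,t,x,z)$ that are smooth up to $h=0$ and converge exponentially, with all derivatives, as $z\to\pm\infty$. It is stable under smooth compositions, under $h\partial_t$ and under $S_\rho$. We use the ansatz
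\[
y^a=\chi_+(z)y_h^+(t,x)+\chi_-(z)y_h^-(t,x)+hY(h,x,z),\qquad Y\in\cC,
\]
where the $y_h^\pm$ are smooth and agree on the front. Their difference is then a smooth multiple of $s=hz$. Hence $\dot y^a$ and $Dy^a$ belong to $\cC$. So does $R$, defined as $h$ times the left side of \eqref{eq.newton}. Its limits $R^\pm$ are $h$ times the residuals of $y_h^\pm+hY^\pm$.

We arrange by induction that
\begin{equation}\label{eq.Pn}
R^\pm=O(h^{n+1})\ \text{ on }\pm s\ge0,\qquad R(h,T(x)+hz,x,z)=O(h^n)\ \text{ for fixed }(x,z).
\end{equation}
Taylor's formula, applied to the exponentially decaying function $R-R^\pm$ on $\pm z\ge0$, then shows that $R=O(h^n)$ uniformly. As $n$ is arbitrary, this suffices. For $n=1$ take $y_h^\pm=y^\pm$ and $Y=\int_{-\infty}^zU-z\chi_+[v]$.

Assume \eqref{eq.Pn}. Let $R_n^\pm(t,x)$ and $R_n(x,z)$ be the coefficients of $h^{n+1}$ and $h^n$ in the two expressions. The function $R_n$ decays exponentially. We add
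\[
h^n(\chi_+\eta^++\chi_-\eta^-)+h^{n+1}Y_n(x,z),
\]
where $\eta^\pm$ have a common trace $\eta_0(x)$ on the front. The first condition in \eqref{eq.Pn} improves by one order if
\begin{equation}\label{eq.outer}
\partial_t^2\eta^\pm-\operatorname{div}\big(W''(\nabla y^\pm)\nabla\eta^\pm\big)=-R_n^\pm\qquad\text{on }\pm s\ge0 .
\end{equation}
In the layer, the velocity changes at order $h^n$ by
\[
U_n=\partial_z\Big(z\sum_\pm\chi_\pm\,\partial_t\eta^\pm|_{s=0}+Y_n\Big),
\]
and $D_\rho y^a$ changes by $\rho\cdot\nabla\eta_0-M_\rho U_n$. So the second condition improves if
\begin{equation}\label{eq.inner}
\cF'(U)U_n=G:=c_1(x)-G_0-\int_{-\infty}^zR_n ,
\end{equation}
where $G_0\in\cC$ is determined by $\nabla\eta_0$ and $c_1$ is free.

Extend the coefficients of \eqref{eq.outer} to $\cI\times\T^d$, keeping them close to $W''(F_0)$. Let $\eta^+$ be any smooth solution. This fixes $\eta_0$ and $\partial_t\eta^+$ on the front. Choose $c_1$ so that $G(+\infty)=(I-Q_{F^+}(k))\partial_t\eta^+$. Then solve for $\eta^-$ with the Cauchy data
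\[
\eta^-=\eta_0,\qquad\partial_t\eta^-=(I-Q_{F^-}(k))^{-1}G(-\infty)\qquad\text{on the front}.
\]
This is possible because $\lambda_{F^-}(k)<1$. Indeed, the front lies in the spacelike Cauchy surface $t=\vartheta(T(x))$, where $0\le\vartheta'\le1$ and $\vartheta$ is the identity on $\cI$ and constant slightly outside it. With these choices \eqref{eq.inner} holds at $z=\pm\infty$. It becomes an equation for $\partial_zY_n$ with a decaying right side, which Lemma \ref{lem.profile} solves. The solution decays at both ends, since $I-Q_{F^+}(k)$ is invertible. Hence $Y_n\in\cC$.
\end{proof}

\subsection{Linear stability of curved fronts}

Let $\cP$ be the linearization at $u^a$ of the operator $u\mapsto\dot u-\sum D_j^*\hat f_j(u)$. We use the variables $(x,z)$ and the norms
\[
|\psi|^2=h^d\sum_x|\psi(x)|^2,\qquad\|w\|^2=\int|w(\cdot,z)|^2dz .
\]
A perturbation is written as $w-\psi\Phi'/h$, where $\psi(x)$ is the delay of the front at the site $x$.

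Since $\cL(0)\Phi'=0$, we can write $\cL(\zeta)\Phi'=\gamma\Phi'+\sum\Delta_\rho(\xi)\Theta_\rho(x,z)$, a finite sum with exponentially decaying $\Theta_\rho$. Integrating \eqref{eq.L} in $z$ and expanding at $\xi=0$ gives
\begin{equation}\label{eq.theta}
\sum_\rho\rho_j\int\Theta_\rho\,dz=[f_j].
\end{equation}
Put $p=(\gamma\psi,D_1\psi,\dots,D_d\psi)$ and $\cB p=\gamma\psi\Phi'+\sum\Theta_\rho D_\rho\psi$. Lemma \ref{lem.approx} gives
\begin{equation}\label{eq.shift}
(\cP+\gamma)(\psi\Phi')=\cB p+O(e^{-c|z|})\psi,
\end{equation}
where the last term involves finitely many translates of $\psi$. We therefore study the system
\begin{equation}\label{eq.lin}
h(\cP+\gamma)w-\cB p=q,\qquad\Phi'(x,0)\cdot w(x,0)=0 .
\end{equation}
Sources are measured by
\[
\|q\|_*=\inf_{q=q_1+q_2}\big((h\gamma)^{-1/2}\|q_1\|+\|\langle z\rangle^2q_2\|\big).
\]

\begin{lemma}\label{lem.local}
Fix $\Gamma>0$. Every point of the front has a neighborhood and constants $C,\gamma_0$, independent of $h$, with the following property. If $\gamma_0\le\gamma\le\Gamma/h$, then every solution of \eqref{eq.lin} supported in this neighborhood, with $w$ of class $H^1$ in $z$, satisfies
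\[
(h\gamma)^{1/2}\|w\|+|p|\le C\|q\|_* .
\]
The same holds at points off the front, with $\psi=0$, $q_2=0$ and no constraint.
\end{lemma}

\begin{proof}
Let $\xi\in[-\pi,\pi]^d$ be dual to $x/h$, put $\zeta=(h\gamma,\xi)$, and let $\Lambda$ be the multiplier $|\zeta|$. Define
\[
\cN^2=h\gamma\|w\|^2+\|\Lambda w\|^2+\|\partial_zw\|^2+|w(0)|^2+|p|^2,\qquad\cE=\|q\|_*+\cN/\gamma .
\]
Then $\|q\|\lesssim\cE$ and $|w(z)|\lesssim\langle z\rangle^{1/2}\cN$. We choose a large number $L$, then the radius $\varrho$ of the neighborhood, and finally $\gamma_0$. Constants $C_*$ may depend on $L$ and $\varrho$. Those implied by $\lesssim$ do not. Put
\[
\cE_L=L^{-1/2}\cN+C_*\cE .
\]

An error of size $C_*h(\|w\|+\|\partial_zw\|+|p|)$ has $*$-norm at most $C_*\cN/\gamma$. We call it \emph{negligible}. Up to such errors, $h(\cP+\gamma)$ has the form \eqref{eq.L}, with coefficients $C_{j\rho}(x,hz,z)$ and with
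\[
S_\rho w(x,z)=w(x+h\rho,\,z-k(x)\cdot\rho).
\]
Moving the slow arguments $(x,hz)$ past a translation is negligible too. We compose each slow argument with a smooth map into a ball of radius $O(\varrho)$ that is the identity near the support. Then all coefficients are defined for $x\in\R^d$ and differ by $O(\varrho)$ from those of the planar profile at the center.

\emph{Step 1: short waves.} Split $w=w^\flat+w^\sharp$, and likewise $\psi$, by a smooth multiplier. We arrange that $|\zeta|\le2L^{-3}$ on the first part and $|\zeta|\ge L^{-3}$ on the second. The kernel of the multiplier has first absolute moment $O(hL^3)$ in $x$. Its commutators with the coefficients and with the shifts $k(x)\cdot\rho$ are therefore negligible. So both parts solve the two equations \eqref{eq.lin} with errors at most $C_*\cE$.

For frozen coefficients, the first equation has left side $\cL(\zeta)(w-\psi\Phi'/h)$. Corollary \ref{cor.coercive} bounds $w^\sharp-\psi^\sharp\Phi'/h$ in $H^1_z$, and the constraint then bounds $\psi^\sharp/h$. The freezing error is $O(\varrho)(\|w^\sharp\|+\|\partial_zw^\sharp\|+|p^\sharp|)$, and it is absorbed when $\varrho$ is small. Hence
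\begin{equation}\label{eq.sharp}
\|w^\sharp\|+\|\partial_zw^\sharp\|+|p^\sharp|\le C_*\cE .
\end{equation}
We regard $w^\flat$ and $\psi^\flat$ as band-limited functions of $x\in\R^d$. Their norms are unchanged, and the same kernel argument shows that their equations hold on $\R^d$ with errors $C_*\cE$.

\emph{Step 2: long waves in the layer.} Let $\cM_x$ be the operator $\cM$ formed with the variable coefficients, and let $m=\cM_xw^\flat$. The equation reads
\begin{equation}\label{eq.flux}
\partial_zm=\cB p^\flat+O(\Lambda w^\flat)+q^\flat,\qquad\|q^\flat\|_*\le C_*\cE,
\end{equation}
where the middle term has bounded range in $z$. In the norm of \eqref{eq.M}, $\cM_x$ differs from the frozen operator by $O(\varrho)$ and a negligible term. So
\begin{equation}\label{eq.normal}
|w^\flat(0)|+\|\partial_zw^\flat\|\lesssim|m(0)|+\|\Lambda w^\flat\|+|p^\flat|+C_*\cE .
\end{equation}

Let $\bar w$ be the convolution of $w^\flat$ in $z$ with a standard mollifier supported in $[-L,L]$, and put $\bar w_\pm=\bar w(\pm2L)$. With $\tilde\nabla=(h\nabla_x,\partial_z)$,
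\begin{equation}\label{eq.moll}
\|\tilde\nabla^2\bar w\|+\|\tilde\nabla^3\bar w\|\lesssim L^{-1}\cN,\qquad
|\tilde\nabla\bar w(z)|+|\tilde\nabla^2\bar w(z)|+|\Lambda\bar w(z)|\lesssim L^{-1/2}\cN
\end{equation}
for $|z|\le3L$. The operator $\cM^\pm-\cA^\pm$ is $\partial_z$ composed with a bounded convolution of finite range. Hence the mollification of $m$ at $\pm2L$ equals $\cA^\pm\bar w_\pm+O(\cE_L)$. Now integrate \eqref{eq.flux} within $|z|\le3L$. The middle term contributes $O(L^{-3}L^{3/2}\cN)$. Using \eqref{eq.theta}, we obtain
\begin{equation}\label{eq.RH}
\big|\cA^+\bar w_+-\cA^-\bar w_--\beta(\zeta)\psi^\flat/h\big|\lesssim\cE_L,\qquad|m(0)|\lesssim|\bar w_+|+|p^\flat|+\cE_L .
\end{equation}

\emph{Step 3: long waves outside the layer.} Mollify the equation for $w^\flat$ and restrict it to $\pm z>2L$. The exponentially localized terms then have $*$-norm $O(L^{-1}\cN)$. In the other terms, expand the translations by Taylor's formula. With $\tilde\partial_j=h\partial_{x_j}-k_j\partial_z$ we get
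\[
\partial_z\bar w=\cG\bar w+\cA^{-1}\sum B_{jl}\tilde\partial_j\tilde\partial_l\bar w+\bar q+\partial_zG_0+\Lambda G_1 .
\]
The last two terms are the integral remainder, with one derivative pulled out. By \eqref{eq.moll},
\begin{equation}\label{eq.sources}
\|\bar q\|_*+\|G_0\|+\|G_1\|+|G_0(\pm2L)|\lesssim\cE_L .
\end{equation}
The function $\mathsf e=\partial_z\bar w-\cG\bar w$ satisfies $\|\mathsf e\|\lesssim\cE_L$ by the equation, and $|\mathsf e(\pm2L)|\lesssim\cE_L$ by \eqref{eq.moll}. Substitute $\partial_z\bar w=\cG\bar w+\mathsf e$ in the second order term. This gives
\begin{equation}\label{eq.outerlin}
\partial_z\bar w=(\cG+\cV)\bar w+\bar q+\partial_zG_0+\Lambda G_1,
\end{equation}
with new sources that still obey \eqref{eq.sources}.

Let $\mathsf S$ be the Hermitian part of the operator with symbol $\Sigma+\Pi$ from Lemma \ref{lem.sym}. Pair \eqref{eq.outerlin} with $\mathsf S\bar w$ and integrate over each half-line. The errors of the calculus and the term $\partial_z\mathsf S$ contribute at most $C_*h\|\bar w\|^2$, which is absorbed by $h\gamma\|\bar w\|^2$. The term $\Pi\cV$ contributes $O(L^{-3})\|\Lambda\bar w\|^2$, which is absorbed as well. We integrate the term $\partial_zG_0$ by parts. By \eqref{eq.sym} and G{\aa}rding's inequality,
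\[
c\int_{\pm z>2L}\big(h\gamma|\bar w|^2+|\Lambda\bar w|^2\big)dz\pm(\mathsf S^\pm\bar w_\pm,\bar w_\pm)\lesssim\cE_L(\cN+|\bar w_\pm|).
\]
In the boundary terms, $\Pi$ contributes only $O(L^{-3})|\bar w_\pm|^2$. Ahead of the shock, the boundary term controls $|\bar w_-|^2$. Behind it, Lemma \ref{lem.sym} and compactness give
\[
(\Sigma^+a,a)+C|\cA^+a-\beta(\zeta)\tau|^2\ge c\,(|a|^2+|\zeta|^2|\tau|^2)
\]
for all vectors $a$ and scalars $\tau$. We apply G{\aa}rding's inequality once more and use \eqref{eq.RH}. The result is
\begin{equation}\label{eq.out}
\int_{|z|>2L}\big(h\gamma|\bar w|^2+|\Lambda\bar w|^2\big)dz+|\bar w_+|^2+|\bar w_-|^2+|p^\flat|^2\lesssim\cE_L(\cN+\cE_L).
\end{equation}

\emph{Step 4: conclusion.} Both $\|w^\flat-\bar w\|$ and the norm of $\bar w$ on $|z|<2L$ are $O(L\cN)$. On the spectrum of $w^\flat$ we have $h\gamma+|\zeta|^2\lesssim L^{-3}$. So \eqref{eq.out} also bounds $h\gamma\|w^\flat\|^2+\|\Lambda w^\flat\|^2$. Together with \eqref{eq.sharp}, \eqref{eq.normal} and \eqref{eq.RH}, this gives $\cN^2\lesssim\cE_L(\cN+\cE_L)$. For large $L$ it follows that $\cN\le C_*\cE$. For large $\gamma_0$ it follows that $\cN\le C_*\|q\|_*$.

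At a point off the front, take $T$ constant, so that $k=0$ and $\cM=\cA=I$. Step 1 then needs only Lemma \ref{lem.diss}. Equation \eqref{eq.flux} bounds $\|\partial_zw^\flat\|$ directly. Step 3 is carried out on the whole line, with $\Sigma=-E$ and with $\Pi$ obtained from \eqref{eq.kyp}. All traces are omitted.
\end{proof}

\begin{theorem}\label{th.linear}
For small $h$, every solution of $\cP\tilde u=\mathsf f$, $\tilde u(0)=0$, on an interval $[0,t']\subset[0,t_*]$ satisfies
\[
\sup_{t,x}|\tilde u(t,x)|\le Ch^{-1-d/2}\sup_{t,x}|\mathsf f(t,x)| .
\]
\end{theorem}

\begin{proof}
In this proof $\|\cdot\|_t=h^{1/2}\|\cdot\|$ is the $L^2$ norm with respect to $dt$. Extend $\mathsf f$ by zero, and fix $t_*<t_1<t_2<t_3$ in $\cI$. Gronwall's lemma gives $|\tilde u(t)|\le e^{C/h}\|\mathsf f\|_t$ up to $t_3$. For a large number $m$ put
\[
\gamma(t)=\min\Big\{\frac\Gamma h,\ \frac m{(t_1-t)_+}\Big\}.
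\]
Let $\tilde u_1$ be $\tilde u\exp(-\int_0^t\gamma)$, cut off between $t_2$ and $t_3$. We fix $\Gamma$, independently of $m$, so large that the weight beats the factor $e^{C/h}$ on $[t_2,t_3]$. Then $\|(\cP+\gamma(t))\tilde u_1\|_t\le2\|\mathsf f\|_t$.

Write $\tilde u_1=w-\psi\Phi'/h$, with $\Phi'$ cut off at a small fixed value of $|s|$. The constraint in \eqref{eq.lin} determines $\psi$ at each site. We define $p$ with the value $\gamma(T(x))$.

The function $1/\gamma$ has Lipschitz constant $1/m$, and $\gamma\gtrsim m$. Take a finite cover by the neighborhoods of Lemma \ref{lem.local}, and refine it by time intervals of length comparable to $m^{1/2}/\gamma$. This gives a partition $\sum\chi_i^2=1$ with bounded overlap, and constants $\gamma_i\le\Gamma/h$, such that
\[
|\nabla_{t,x}\chi_i|+|\gamma-\gamma_i|\lesssim m^{-1/2}\gamma\qquad\text{on }\operatorname{supp}\chi_i .
\]
Apply the lemma, with the constant $\gamma_i$, to $\chi_iw$ and $\chi_i(T(x),x)\psi$. The localization and \eqref{eq.shift} produce errors of two kinds. The first is $O(m^{-1/2}h\gamma)w$, which we put in $q_1$. The second is $O(m^{-1/2}\langle z\rangle e^{-c|z|})p$, which we put in $q_2$. In patches off the front the second kind is exponentially small in $1/h$, and we put it in $q_1$. Summing the squares gives
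\[
\|\gamma^{1/2}w\|_t^2+|p|^2\le C\|\mathsf f\|_t^2+Cm^{-1}\big(\|\gamma^{1/2}w\|_t^2+|p|^2\big).
\]
We fix $m$ so that the last term is absorbed.

The weight is bounded below on $[0,t_*]$, and $\|\psi\Phi'/h\|_t\lesssim h^{-1/2}|\psi|$. So the norm of $\tilde u$ on $[0,t_*]$ is at most $Ch^{-1/2}\|\mathsf f\|_t$. The equation gives $\frac d{dt}|\tilde u|^2\lesssim h^{-1}|\tilde u|^2+|\mathsf f|^2$, whence $|\tilde u(t)|\lesssim h^{-1}\|\mathsf f\|_t$. Passing to the maximum over the sites costs a factor $h^{-d/2}$.
\end{proof}

\subsection{The continuum limit}

\begin{theorem}\label{th.main}
Assume {\rm(H1)--(H3)}. There is $\delta_0>0$ such that the following holds for every shock front $y$ of size $\delta_0$ on $\cI$ and every $[0,t_*]\subset\cI$. There are constants $h_0,c,C>0$ and, for each $h\le h_0$, initial positions and velocities for the lattice, such that every solution $y_h$ of \eqref{eq.newton} whose data are within $h^{d+6}$ of these in the maximum norm exists on $[0,t_*]$ and satisfies
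\begin{equation}\label{eq.main}
|y_h-y|\le Ch,\qquad|\dot y_h-\partial_ty|+\sum_j|D_jy_h-\partial_jy|\le C\big(h+e^{-c|t-T(x)|/h}\big)
\end{equation}
at every site and every time. Near the front,
\begin{equation}\label{eq.layer}
\big(\dot y_h,(D_jy_h)_j\big)=\Phi\Big(x,\frac{t-T(x)}h\Big)+O\big(h+|t-T(x)|\big).
\end{equation}
\end{theorem}

\begin{proof}
Take $y^a$ from Lemma \ref{lem.approx} with $n=d+4$, and use its data at $t=0$. The states of $y_h$ and of $y^a$ are discrete gradients, so the added terms in \eqref{eq.first} vanish on both. Their difference $\tilde u$ therefore satisfies
\[
\cP\tilde u=O\big(h^{-1}\max_x|\tilde u(t,x)|^2+h^{d+4}\big),\qquad\tilde u(0)=O(h^{d+5}),
\]
as long as it is bounded by one. Let $\mathsf m(t')$ be its maximum norm on $[0,t']$. Theorem \ref{th.linear}, applied to $\tilde u-\tilde u(0)$, gives
\[
\mathsf m\le Ch^{3+d/2}+Ch^{-2-d/2}\mathsf m^2 .
\]
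By continuity, for small $h$ the solution exists up to $t_*$ and $\mathsf m\le2Ch^{3+d/2}$. The bounds on velocity and strain now follow from Lemma \ref{lem.approx}. The bound on the positions follows by integrating $\dot y_h-\dot y^a$ in time.
\end{proof}

\section{Examples and consequences}\label{sec.examples}

\subsection{Lennard-Jones crystals}

Let $\cR$ consist of the vectors $\mathbf e_i$ and $\mathbf e_i-\mathbf e_j$, $i<j$. Let $F_0$ map them to the edges $n_\rho$ of a regular unit simplex. This is the triangular lattice for $d=2$ and the face-centered cubic lattice for $d=3$. Take
\[
V(e)=\sum_\rho\phi(|e_\rho|),\qquad\phi(\tau)=\tau^{-12}-2\tau^{-6},\qquad\kappa_\rho(e)=\kappa\,\frac{e_\rho\otimes e_\rho}{|e_\rho|^2},
\]
with any $\kappa>0$. These dashpots act along the bonds and do not resist rigid rotations. We have $\phi'(1)=0$, $\phi''(1)=72$ and $\phi'''(1)=-21\phi''(1)$.

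The numbers $n_\rho\cdot Gn_\rho$ determine the symmetric part of $G$. This gives (H2). It also gives (H1), since $|\operatorname{sym}(a\otimes a')|^2\ge\frac12|a|^2|a'|^2$ for complex vectors. For a longitudinal wave in the spatial direction $n$, put $c_\rho=n\cdot n_\rho$. Then
\[
W'''(F_0)[n\otimes F_0^Tn]^3=\phi''(1)\sum_\rho\big(3c_\rho^4-24c_\rho^6\big).
\]
For $d=2$ the longitudinal acoustic eigenvalue is three times the transverse one. Also $\sum c_\rho^4=9/8$ and $\sum c_\rho^6\ge27/32$. So (H3) holds in all directions. For $d=3$ and $n$ along a cube axis, the ratio of the eigenvalues is two and the sum above equals $-9$. So (H3) holds near these directions.

\subsection{Curved fronts}

Shock fronts as in Definition \ref{def.front} exist in abundance. Take a smooth boundary $\{T=0\}$ in $\T^d$ with normals in $\cD$. For the triangular lattice this may be any smooth simple closed curve that bounds a domain. Put $y^+=F_0x$, and choose $|\nabla T|$ so that $\lambda_{F_0}(\nabla T)$ is slightly larger than one on this boundary. The jump conditions then determine Cauchy data for $y^-$ on the front, which is spacelike for the state ahead. Solve \eqref{eq.cb} locally from these data, extend the resulting data at $t=0$ to the torus, and solve again. This produces a shock front on a short time interval.

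\subsection{Rates and dissipation}

Near the front, the number of sites with $jh\le|t-T(x)|<(j+1)h$ is $O(h^{1-d})$. By \eqref{eq.main}, velocity and strain therefore converge in the discrete $L^p$ norm with rate $h^{1/p}$, $1\le p<\infty$, uniformly in time. The profile in \eqref{eq.layer} is continuous, so this rate is attained in space-time whenever the front is present in $(0,t_*)$.

The lattice energy $h^d\sum_x(\frac12|\dot y_h|^2+V(Dy_h))$ consequently differs from the continuum energy by $O(h)$. The work of the dashpots thus equals the energy lost at the shock, up to $O(h)$, whatever the friction coefficients are. A weak Lax shock loses a strictly positive amount of energy. For $\kappa_\rho=0$ the lattice energy is conserved, and so \eqref{eq.main} is impossible without friction.

\section{Conclusions}\label{sec.concl}

We have shown that the dynamic Cauchy--Born rule remains valid across weak curved shocks in two and more dimensions, provided the atoms feel some friction. The friction determines the internal structure of the layer and the admissible shock strength, but it does not appear in the limit equation. The proof rests on the existence and spectral stability of planar lattice profiles, and on a linear estimate for curved fronts that is uniform in the lattice spacing.

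Strong shocks, shocks of the slower families, the formation of a shock from smooth data, and unprepared initial data are not covered. These cases remain open.

\end{document}
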